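\documentclass[a4paper,11pt,reqno,oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\jp}{\langle p\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Solutions without incoming radiation]{Solutions to the Einstein--Maxwell--Vlasov equations\\ without incoming radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An isolated system in general relativity is usually modeled by matter that falls in from the infinite past while no radiation comes in. Outside symmetry, the existence of such solutions to the nonlinear field equations is an old problem. We solve it for collisionless matter. Given any smooth, compactly supported asymptotic distribution of massive particles, neutral or charged, we construct in the remote past a solution to the Einstein--Maxwell--Vlasov equations that has this distribution as its scattering data. The solution is asymptotically flat, past causally geodesically complete, free of incoming radiation, and unique in its class. Neither smallness nor symmetry is assumed. The proof adapts the method of Bauer, Deckert, D\"urr and Hinrichs for two charges on a line, in which a solution is obtained as the limit of solutions started on logarithmically corrected asymptotes.\\

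\textbf{Keywords:} Einstein--Vlasov equations; Vlasov--Maxwell equations; isolated systems; modified wave operators
\end{abstract}

\maketitle

\section{Introduction}

A collisionless gas of massive particles, coupled to its own gravitational and electromagnetic fields, is governed by the Einstein--Maxwell--Vlasov (EMV) equations. In coordinates $X=(t,x)\in\R\times\R^3$ they read
\begin{equation}\label{EMV}
\begin{gathered}
R_{\mu\nu}-\tfrac12Rg_{\mu\nu}=8\pi G\,T_{\mu\nu}\,,\qquad
\nabla^\mu\cF_{\mu\nu}=-4\pi J_\nu\,,\\
\partial_tf+\nabla_pH\cdot\nabla_xf-\nabla_xH\cdot\nabla_pf=0\,.
\end{gathered}
\end{equation}
Here $g$ is a metric of signature $(-,+,+,+)$, $\cF=dA$ is the electromagnetic field, $f(t,x,p)\ge0$ is the particle distribution, and $p=(p_1,p_2,p_3)$ is the canonical momentum. The speed of light is one and $G\ge0$ is Newton's constant. We allow finitely many species. After absorbing the masses into $f$, each species has unit mass and some charge $e\in\R$. We suppress the dependence on the species, and every integral over momenta includes the sum over species. With $k_\mu=p_\mu-eA_\mu$, the Hamiltonian $H=-p_0$ is determined by $g^{\mu\nu}k_\mu k_\nu=-1$ and $k^0>0$. The sources are
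\[
J^\mu=\int\frac{e\,k^\mu f\,dp}{k^0\sqrt{|\det g|}}\,,\qquad
T^{\mu\nu}=\int\frac{k^\mu k^\nu f\,dp}{k^0\sqrt{|\det g|}}
+\frac1{4\pi}\Big(\cF^{\mu\lambda}\cF^\nu{}_\lambda-\tfrac14g^{\mu\nu}\cF^{\alpha\beta}\cF_{\alpha\beta}\Big).
\]
Neutral particles give the Einstein--Vlasov equations. For $G=0$ and the Minkowski metric $g=\eta$ one obtains the relativistic Vlasov--Maxwell equations.

The usual picture of an isolated system is that its matter arrives from the infinite past and that no radiation arrives with it. We prove that \eqref{EMV} has such a solution for every smooth, compactly supported distribution of incoming particles; see Theorem~\ref{main} below. The equations are invariant under time reversal. To avoid signs, all formulas will be written for $t\to+\infty$, where the matter disperses and no radiation goes out.

The absence of radiation is a condition at infinity, and it cannot be read off from Cauchy data. One therefore has to solve the equations from infinity, which raises three difficulties. The forces have long range, so the particles do not approach straight lines. The light cones of $g$ drift away logarithmically from those of $\eta$. Finally, approximate solutions violate the constraint equations and thus do not supply admissible initial data.

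That approximation schemes for radiating systems rest on unproved assumptions about such solutions was stressed by Ehlers, Rosenblum, Goldberg and Havas \cite{ERGH}. The field of infalling masses was studied perturbatively by Walker and Will \cite{WW} and by Damour \cite{Damour}, and it underlies Christodoulou's argument against a smooth null infinity \cite{Chr}. Kehrberger \cite{Keh} and Kadar and Kehrberger \cite{KK} proved rigorous results in this direction. They work outside the matter and prescribe data on a timelike boundary or on an ingoing null cone. For the Einstein--Vlasov equations without symmetry, small Cauchy data are known to disperse \cite{FJS,LT}, but these theorems do not allow one to prescribe the asymptotic state or to exclude radiation. In spherical symmetry there are large solutions that are complete in one time direction \cite{AKR,And}, and gravitational waves are absent for reasons of symmetry. For the complementary regime of bound orbits around a black hole, see \cite{Eo}.

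More is known without Einstein's equations. For the Vlasov--Poisson equations, solutions with prescribed scattering data of any size were constructed by Flynn, Ouyang, Pausader and Widmayer \cite{FOPW} and by Schlue and Taylor \cite{ST}. For the Vlasov--Maxwell equations, Calogero \cite{Cal} found small solutions without incoming radiation. Bigorgne \cite{Big} constructed a modified wave operator which admits radiation and unbounded momenta but requires a small distribution function. To our knowledge, Theorem~\ref{main} is the first construction from scattering data for the Einstein--Vlasov equations without symmetry. For $G=0$ it removes the smallness condition in the case of compactly supported data without radiation.

Our strategy comes from the work of Bauer, Deckert, D\"urr and Hinrichs \cite{BDDH} on two point charges on a line, which builds on \cite{Bauer,DH}. They first identify the logarithmically corrected asymptotes of a solution. They then start \emph{conditional solutions} on these asymptotes at a remote time $T$, bound them uniformly in $T$ by a continuation argument, and pass to the limit. We take the same two steps. In our setting the uniform estimate loses a large power of $T$, so the asymptotes must first be refined to all orders. This device is used in \cite{ST} for the Vlasov--Poisson equations and in Hintz's gluing constructions \cite{Hintz} for Einstein's equations; see \cite{DHR,LS} for other constructions from infinity.

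Three observations make the strategy work for \eqref{EMV}. First, a field without radiation gains a full power of decay with every derivative, also across the light cone. The flat Green's operator preserves this property, so the drift of the light cones never enters. Second, the largest error in the Vlasov equation is a spatial divergence, and its effect on the fields is smaller by one order. Third, the gauge conditions, and with them the constraints, hold automatically in the limit.

In Section~\ref{asymptotes} we determine the asymptotes and rewrite the equations relative to them. Section~\ref{central} contains Theorem~\ref{main} and its proof, with two technical arguments deferred to Sections~\ref{secrefine} and \ref{secenergy}.

\section{Asymptotic behavior of potential solutions}\label{asymptotes}

We write $g=\eta+h$ and $\psi=(h,A)$, and we look for solutions in harmonic and Lorenz gauge,
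\begin{equation}\label{gauge}
\Gamma_\nu:=g_{\nu\lambda}g^{\alpha\beta}\Gamma^\lambda_{\alpha\beta}=0\,,\qquad
\Lambda:=g^{\mu\nu}\partial_\mu A_\nu=0\,.
\end{equation}
Following Choquet-Bruhat \cite{CB}, we replace the field equations by the reduced equations
\begin{equation}\label{reducedgeo}
R_{\mu\nu}-\nabla_{(\mu}\Gamma_{\nu)}=8\pi G\big(T_{\mu\nu}-\tfrac12g_{\mu\nu}T^\lambda{}_\lambda\big)\,,\qquad
\nabla^\mu\cF_{\mu\nu}+\partial_\nu\Lambda=-4\pi J_\nu\,,
\end{equation}
where $\Gamma_\nu$ is treated as a one-form. With $\partial=(\partial_t,\nabla_x)$ they take the form
\begin{equation}\label{wave}
g^{\alpha\beta}(\psi)\,\partial_\alpha\partial_\beta\psi=Q(\psi)(\partial\psi,\partial\psi)-\int\Theta(\psi,p)f\,dp\,.
\end{equation}
Here $Q(\psi)$ is a bilinear map and
\[
\Theta(\psi,p)=\frac{\big(16\pi G(k_\mu k_\nu+\frac12g_{\mu\nu}),\ 4\pi e\,k_\mu\big)}{k^0\sqrt{|\det g|}}\,.
\]
Put $\jp=\sqrt{1+|p|^2}$, $\hat p=p/\jp$ and $u^\mu=(\jp,p)$. The Hamiltonian is a function of $\psi(t,x)$ and $p$, with the expansion
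\begin{equation}\label{Hexp}
H(\psi,p)=\jp-\frac{\frac12h_{\mu\nu}u^\mu u^\nu+eA_\mu u^\mu}{\jp}+O(|\psi|^2)\,.
\end{equation}

Fix $\delta>0$ so small that, for $|\psi|\le2\delta$, the functions $g^{\alpha\beta},Q,\Theta,H$ are smooth, $g^{00}\le-\frac12$, $(g^{ij})\ge\frac12$, and causal curves have coordinate speed at most $2$. We compose these four functions with a smooth map into the ball $|\psi|\le 2\delta$ which is the identity for $|\psi|\le\delta$. They are then defined for all $\psi$. Our solution will satisfy $|\psi|\le\delta$, so the modification has no effect in the end.

Let $|X|=(t^2+|x|^2)^{1/2}$. On a half-space $t\ge t_*>0$ we denote by $S^m$ the space of smooth functions with
\[
|\partial^\alpha a(X)|\le C_\alpha|X|^{m-|\alpha|}\qquad\text{for all }\alpha\,.
\]
We set $S^{m+}=\bigcap_{\varepsilon>0}S^{m+\varepsilon}$ and $S^{-\infty}=\bigcap_mS^m$. An outgoing wave $|x|^{-1}w(t-|x|)$ with $w'\not\equiv0$ does not belong to $S^{-1}$. Thus $\psi\in S^{-1}$ expresses the absence of radiation. Let $\Box=-\partial_t^2+\Delta$, and let
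\[
\Box^{-1}s(X)=-\frac1{4\pi}\int_{\R^3}\frac{s(t+|\xi|,x+\xi)}{|\xi|}\,d\xi
\]
be the advanced potential.

\begin{lemma}\label{green}
Let $m<0$. If $s\in S^{m-2}$, then $\Box^{-1}s\in S^m$ and $\Box\Box^{-1}s=s$. If $a\in S^m$, then $a=\Box^{-1}\Box a$.
\end{lemma}

\begin{proof}
Since $|x+\xi|+2(t+|\xi|)\ge|x|+2t+|\xi|$, the argument of $s$ has length at least $c(|X|+|\xi|)$. Differentiating under the integral gives
\[
|\partial^\alpha\Box^{-1}s|\le C\int_0^\infty(|X|+r)^{m-2-|\alpha|}\,r\,dr\le C|X|^{m-|\alpha|}\,.
\]
For $a\in S^m$, Kirchhoff's formula with data at time $T$ writes $a(X)$ as the part $|\xi|\le T-t$ of the integral $\Box^{-1}\Box a$, plus a term bounded by $C\sup_x(|a|+T|\partial a|)(T,x)\le CT^m$. Letting $T\to\infty$ proves the second claim. Applied to $s$, it gives $\Box\Box^{-1}s=\Box^{-1}\Box s=s$.
\end{proof}

From now on we fix $0\le f_\infty\in C_c^\infty(\R^6)$, a function of $z=(y,p)$, and put $n(p)=\int f_\infty(y,p)\,dy$. The following definitions are motivated by a heuristic picture, which the proofs do not use. Seen from far away, the particles move on the rays $x=t\hat p$. The source in \eqref{wave} should therefore be close to
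\[
\sigma_\infty(t,x):=\int\Theta(0,p)\,n(p)\,\delta_0(x-t\hat p)\,dp
=t^{-3}\big[\jp^5\,\Theta(0,p)\,n(p)\big]_{\hat p=x/t}\,,
\]
where $\delta_0$ is the Dirac measure. This function is smooth for $t>0$, homogeneous of degree $-3$, and supported in $|x|<t$. By Lemma~\ref{green},
\[
\psi_\infty=(h_\infty,A_\infty):=-\Box^{-1}\sigma_\infty
\]
belongs to $S^{-1}$, and it is homogeneous of degree $-1$. It is a superposition of boosted Newton and Coulomb potentials. With indices moved by $\eta$,
\begin{equation}\label{psiinf}
\psi_\infty(X)=\int\frac{\big(G(4u_\mu u_\nu+2\eta_{\mu\nu}),\ e\,u_\mu\big)}{\sqrt{(u_\lambda X^\lambda)^2+X_\lambda X^\lambda}}\;n(p)\,dp\,.
\end{equation}

Along the ray $x=t\hat p$, the linear term of \eqref{Hexp} evaluated at $\psi_\infty$ equals $\Phi(p)/t$ with a smooth function $\Phi$. Inserting \eqref{psiinf}, we find
\begin{equation}\label{Phi}
\Phi(p)=\int\frac{ee'\gamma-G(2\gamma^2-1)}{\sqrt{\gamma^2-1}}\;n(q)\,dq\,,\qquad\gamma=\jp\langle q\rangle-p\cdot q\,,
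\end{equation}
where $e'$ is the charge belonging to $q$. The kernel is familiar from the infrared phases of Weinberg \cite{Wein}. Since $1/t$ is not integrable, we follow Dollard \cite{Dol} and include this term in the free motion. Our asymptotes are thus
\begin{equation}\label{asym}
x=y+\nabla_pW(t,p)=y+t\hat p+\nabla\Phi(p)\ln t\,,\qquad W(t,p):=t\jp+\Phi(p)\ln t\,.
\end{equation}
For $G=0$ and collinear velocities $v=\hat p$, $v'=\hat q$, the derivative in $p$ of the kernel in \eqref{Phi} has modulus $|ee'|(1-v^2)^{3/2}(1-v'^2)(v-v')^{-2}$. This is exactly the coefficient of the logarithm in \cite{BDDH}.

We describe the matter by its \emph{profile}
\[
F(t,y,p):=f\big(t,y+\nabla_pW(t,p),p\big)\,.
\]
To pass between the two sets of variables we use
\[
\tilde a(t,y,p):=a\big(t,y+\nabla_pW(t,p)\big)\,,\qquad
\cM b(t,x):=\int b\big(t,x-\nabla_pW(t,p),p\big)\,dp\,.
\]
The substitution \eqref{asym} is canonical, and the transformed Hamiltonian is
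\[
K[\psi]:=H(\tilde\psi,p)-\jp-\frac{\Phi(p)}t\,.
\]
Write $\{F,K\}=\nabla_pK\cdot\nabla_yF-\nabla_yK\cdot\nabla_pF$. Then \eqref{wave} and the Vlasov equation become the \emph{reduced system}
\begin{equation}\label{reduced}
\begin{split}
\cR_1(\psi,F)&:=g^{\alpha\beta}(\psi)\,\partial_\alpha\partial_\beta\psi-Q(\psi)(\partial\psi,\partial\psi)+\cM\big(\Theta(\tilde\psi,p)F\big)=0\,,\\
\cR_2(\psi,F)&:=\partial_tF+\{F,K[\psi]\}=0\,.
\end{split}
\end{equation}
For an arbitrary pair $(\psi,F)$ we call $\cR_1$ and $\cR_2$ its residuals.

Let $B_r$ be the closed $r$-neighborhood of $\supp f_\infty$, and fix an open ball $B\subset\R^6$ that contains $B_2$. As $t\to\infty$, $W/t$ tends to $\jp$ locally uniformly with all derivatives in $p$. Hence there are $t_1\ge2$ and $c>0$ such that
\begin{equation}\label{convex}
\nabla_p^2W\ge ct\qquad\text{on }\overline B\text{ for }t\ge t_1\,.
\end{equation}
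All times below are at least $t_1$. We denote by $P^m$ the space of smooth functions $b(t,z)$, $z\in\overline B$, with
\[
|(t\partial_t)^j\partial_z^\alpha b|\le C_{j,\alpha}\,t^m\qquad\text{for all }j,\alpha\,.
\]
The subspace $P^m_c$ consists of those supported in a compact subset of $B$ that does not depend on $t$; they are extended by zero. The symbols $m+$ and $-\infty$ have the same meaning as before. In both scales, orders add under multiplication. Moreover, if $\beta$ is smooth, $\psi$ has order $-1$ and $a$ has order $m\le-1$, then $\beta(\psi)$ has order $0$ and $\beta(\psi+a)-\beta(\psi)$ has order $m$. At a fixed time we use the norms
\[
\|a\|_{k,M}:=t^{-3/2}\sum_{|\alpha|\le k}\big\|(|X|/t)^M(t\nabla_x)^\alpha a(t,\cdot)\big\|_{L^2(\R^3)}\,.
\]
By scaling, Sobolev's inequality gives $(|X|/t)^M|(t\nabla_x)^\alpha a|\le C\|a\|_{k,M}$ for $|\alpha|\le k-2$, with $C$ independent of $t$.

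\begin{lemma}\label{transfer}
The following statements hold.
\begin{enumerate}[(i)]
\item If $a\in S^m$ with $m\le0$, then $\tilde a\in P^m$ and $\nabla_y\tilde a\in P^{m-1}$.
\item If $b\in P_c^m$, then $\cM b\in S^{m-3}$ and $\cM(\nabla_yb)\in S^{m-4}$.
\item At each time, and for $b$ supported in $B$,
\[
\|\tilde a\|_{H^k(B)}\le C\|a\|_{k,0}\,,\qquad\|\cM b\|_{k,M}\le Ct^{-3}\|b\|_{H^k}\,,
\]
with $C$ independent of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operators $\nabla_y$, $\nabla_p$ and $t\partial_t$, applied to $\tilde a$, act on $a$ as $\nabla_x$, $\nabla_p^2W\,\nabla_x$ and $t\partial_t+t\nabla_p\partial_tW\cdot\nabla_x$. The coefficients $\nabla_p^2W$ and $t\nabla_p\partial_tW$ lie in $P^1$, which gives (i). By \eqref{convex}, the map $p\mapsto\nabla_pW$ is injective with Jacobian at least $c^3t^3$. Hence $\|\tilde a\|_{L^2(B)}\le Ct^{-3/2}\|a\|_{L^2}$, and the first bound in (iii) follows by the chain rule.

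The function $\cM b$ is supported in $|x|\le Ct$. For fixed $(t,x)$, the momenta that contribute to it fill a set of measure at most $Ct^{-3}$, again by \eqref{convex}. Therefore
\[
|\cM b|\le Ct^{-3}\sup|b|\,,\qquad\|\cM b\|_{L^2}\le Ct^{-3/2}\|b\|_{L^2}\,.
\]
Let $Y=(\nabla_p^2W)^{-1}\in P^{-1}$. The integral over $p$ of $\partial_{p_j}\big[(Y_{ij}b)(t,x-\nabla_pW,p)\big]$ vanishes. This proves the second equality in
\begin{equation}\label{Mder}
\partial_{x_i}\cM b=\cM(\partial_{y_i}b)=\cM\big(\partial_{p_j}(Y_{ij}b)\big)\,,\qquad
\partial_t\cM b=\cM\big(\partial_tb-\dv_y(b\,\nabla_p\partial_tW)\big)\,,
\end{equation}
and the other two are immediate. Thus every derivative $\partial$ maps $\cM(P_c^m)$ into $\cM(P_c^{m-1})$, and $t\nabla_x$ costs one derivative of $b$ with bounded coefficients. Iterating gives (ii) and the second bound in (iii).
\end{proof}

The next lemma confirms that the asymptotes have been chosen correctly.

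\begin{lemma}\label{leading}
Let $\psi\in S^{-1}$ and $F-f_\infty\in P_c^{-1+}$. Then
\[
\cM\big(\Theta(\tilde\psi,p)F\big)-\sigma_\infty\in S^{-4+}\,.
\]
If also $\psi-\psi_\infty\in S^{-2+}$, then $K[\psi]\in P^{-2+}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{transfer} we may replace $\Theta(\tilde\psi,p)F$ by $b=\Theta(0,p)f_\infty$. For small $|s|$, let $q_s$ be the inverse of $p\mapsto\hat p+s\nabla\Phi(p)$ on the momenta occurring in $B$. Using $y$ instead of $p$ as the variable of integration, we get
\[
\cM b(t,x)=t^{-3}\int b\Big(y,q_s\Big(\frac{x-y}t\Big)\Big)\det Dq_s\Big(\frac{x-y}t\Big)\,dy\,,\qquad s=\frac{\ln t}t\,.
\]
The right-hand side is $t^{-3}\Psi(\frac{\ln t}t,\frac1t,\frac xt)$, where $\Psi$ is smooth and compactly supported in its last argument. Since $t^{-3}\Psi(0,0,\frac xt)=\sigma_\infty$, Taylor's formula proves the first claim.

For the second claim, homogeneity gives
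\[
\tilde\psi_\infty=\frac1t\,\psi_\infty\Big(1,\hat p+\frac{y+\nabla\Phi(p)\ln t}t\Big)\,.
\]
Hence $\tilde\psi-t^{-1}\psi_\infty(1,\hat p)\in P^{-2+}$. By \eqref{Hexp} and the definition of $\Phi$, the terms of order $1/t$ in $K[\psi]$ cancel.
\end{proof}

\section{Main result and its proof}\label{central}

We denote by $\cX$ the class of pairs $(\psi,F)$ with
\[
\psi-\psi_\infty\in S^{-2+}\,,\qquad F-f_\infty\in P_c^{-1+}\,.
\]

\begin{theorem}[Solutions without radiation]\label{main}
Let $G\ge0$, and let a function $0\le f_\infty\in C_c^\infty(\R^6)$ be given for each species. Define $\psi_\infty$ and $\Phi$ by \eqref{psiinf} and \eqref{Phi}. Then there are a time $t_0$ and a smooth solution $(g,A,f)$ to the EMV equations \eqref{EMV} on $[t_0,\infty)\times\R^3$, with $f\ge0$, that has the following properties.
\begin{enumerate}[(i)]
\item The gauge conditions \eqref{gauge} hold and $(\psi,F)\in\cX$. In particular, for every $\varepsilon>0$,
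\[
\sup_{y,p}\big|f\big(t,y+t\hat p+\nabla\Phi(p)\ln t,p\big)-f_\infty(y,p)\big|\le C_\varepsilon t^{-1+\varepsilon}\,.
\]
If $G=0$, then $g=\eta$.
\item The slice $\{t=t_0\}$ is an asymptotically flat Cauchy surface, and the spacetime is future causally geodesically complete.
\item There is no outgoing radiation: $\psi\in S^{-1}$, and $\psi$ is the advanced potential of $\Box\psi$. Along every future-directed null geodesic with affine parameter $\lambda$, and in every parallel frame, the Riemann tensor is $O(\lambda^{-3})$ and $\cF$ is $O(\lambda^{-2})$.
\item Any other solution that satisfies \eqref{gauge}, $\psi\in S^{-1}$, and $F-f_\infty\in P_c^{-1+}$ for some ball $B$, coincides with this one for all large $t$.
\end{enumerate}
\end{theorem}

After time reversal, the theorem describes matter that falls in from the infinite past with no incoming radiation. One may, for instance, take for $f_\infty$ a sum of $N$ bumps, which gives $N$ clouds with arbitrary masses, charges, velocities and impact parameters. The clouds are not gravitationally bound bodies. The theorem also makes no statement about the other side of the slice $\{t=t_0\}$, where collapse may occur; compare \cite{And}. For $G=0$ and a single species, the global regularity theorem in the recent preprint \cite{OAI} would extend our solution to all times. We do not use that result.

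We now state the lemmata on which the proof rests. The first one refines the asymptotes until they solve the reduced system up to rapidly decaying errors.

\begin{lemma}\label{refine}
There is a pair $(\bar\psi,\bar F)\in\cX$ on $t\ge t_1$ with $\supp\bar F(t)\subset\supp f_\infty$ and
\begin{equation}\label{rapid}
r_1:=\cR_1(\bar\psi,\bar F)\in S^{-\infty}\,,\qquad r_2:=\cR_2(\bar\psi,\bar F)\in P_c^{-\infty}\,.
\end{equation}
Any two pairs in $\cX$ that satisfy \eqref{rapid} differ by an element of $S^{-\infty}\times P_c^{-\infty}$.
\end{lemma}

The proof is given in Section~\ref{secrefine}. We measure the deviation $(a,b)=(\psi-\bar\psi,F-\bar F)$ of a solution from such a pair by
\[
N_{k,M}(t):=t\|a\|_{k,M}+t^2\|\partial a\|_{k,M}+\|b\|_{H^k}\,.
\]
For $T>t_1$, the \emph{conditional solution} $(\psi_T,F_T)$ is the solution to \eqref{reduced} with
\[
a=\partial_ta=0\,,\qquad b=0\qquad\text{at }t=T\,.
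\]
We use the classical local theory for a quasilinear wave equation coupled to a Vlasov equation \cite{CB,Ring} in the following form. The conditional solution exists and is smooth on some interval $(\tau,T]$, and $a,\partial_ta,b$ are continuous in $t$ with values in every Sobolev space $H^k$. It extends beyond $\tau>t_1$ if $N_{12,0}$ stays bounded and $\supp F_T(t)$ stays in a compact subset of $B$. This theory concerns the reduced system only. It requires neither the constraints nor a sign of $F$.

\begin{lemma}\label{uniform}
There is $t_0>t_1$ such that, for all $T>t_0$, the conditional solution exists on $[t_0,T]$ and satisfies there
\[
\supp F_T(t)\subset B_1\,,\qquad N_{k,M}(t)\le C_{k,M,L}\,t^{-L}\qquad\text{for all }k,M,L\,.
\]
The constants do not depend on $T$.
\end{lemma}

As in \cite{BDDH}, we first prove the estimate under a weaker a priori assumption and then remove that assumption by continuation.

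\begin{lemma}\label{energy}
Let $(\bar\psi,\bar F)\in\cX$ be any pair satisfying \eqref{rapid}, and let $k\ge12$, $M\ge0$ and $C_0>0$. Let $(\bar\psi+a,\bar F+b)$ be a smooth solution to \eqref{reduced} on $[\tau,T]$, with $a,\partial_ta,b$ continuous in every Sobolev space. Assume that
\begin{equation}\label{low}
\supp b(t)\subset B\,,\qquad N_{\lfloor k/2\rfloor+6,\,0}(t)\le C_0\qquad\text{for }t\in[\tau,T]\,.
\end{equation}
Then, on this interval,
\begin{equation}\label{gronwall}
N_{k,M}(t)\le C\Big(\frac Tt\Big)^CN_{k,M}(T)
+C\int_t^T\Big(\frac st\Big)^C\big(s^2\|r_1(s)\|_{k,M}+\|r_2(s)\|_{H^k}\big)\,ds\,.
\end{equation}
The constant $C$ depends on $k,M,C_0$ and $(\bar\psi,\bar F)$, but not on $\tau$ or $T$.
\end{lemma}

We postpone the proof to Section~\ref{secenergy}. The exponent $C$ in \eqref{gronwall} is not small, which is why Lemma~\ref{refine} is needed.

\begin{proof}[Proof of Lemma~\ref{uniform}]
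For a conditional solution the first term in \eqref{gronwall} vanishes. By \eqref{rapid}, the second is $O(t^{-L})$ for every $L$, uniformly in $T$. Suppose that
\begin{equation}\label{boot}
N_{12,0}(t)\le\frac1t\,,\qquad\supp F_T(t)\subset B_1\qquad\text{for }t\in[\tau,T]\,.
\end{equation}
This is true for $\tau$ close to $T$. Lemma~\ref{energy} with $k=12$, $M=0$ and $C_0=1$ gives $N_{12,0}(t)\le C_1t^{-2}$. By Lemma~\ref{leading} and Sobolev's inequality,
\[
|\nabla_zK[\psi_T]|\le|\nabla_zK[\bar\psi]|+C\sup_x\big(|a|+t|\nabla_xa|\big)\le Ct^{-3/2}\qquad\text{on }B\,.
\]
The function $F_T$ is constant along the Hamiltonian flow of $K[\psi_T]$, and $\supp F_T(T)\subset\supp f_\infty$. Hence $\supp F_T(t)$ lies within distance $C_2t^{-1/2}$ of $\supp f_\infty$.

The constants $C_1,C_2$ are independent of $\tau$ and $T$. Choose $t_0>t_1$ with $C_1t_0^{-1}\le\frac12$ and $C_2t_0^{-1/2}\le\frac12$. If $\tau\ge t_0$, then \eqref{boot} implies $N_{12,0}(t)\le\frac1{2t}$ and $\supp F_T(t)\subset B_{1/2}$ on $[\tau,T]$. By continuity and the local theory, the solution extends to $[t_0,T]$ and satisfies \eqref{boot} there.

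Lemma~\ref{energy} now gives the claim for $k=12$ and all $M,L$. For $k\ge13$ we have $\lfloor k/2\rfloor+6\le k-1$. The claim for $k-1$ therefore implies \eqref{low} for $k$, and we conclude by induction.
\end{proof}

The conditional solutions need not satisfy the gauge conditions. For their limit, these conditions will follow from a vanishing lemma.

\begin{lemma}\label{vanish}
On $t\ge t_0$ let $\psi\in S^{-1}$, and let $a\in S^m$ with $m<0$ solve a linear system
\[
g^{\alpha\beta}(\psi)\,\partial_\alpha\partial_\beta a=c_1\,\partial a+c_2\,a\,,\qquad c_1\in S^{-2}\,,\quad c_2\in S^{-3}\,.
\]
Then $a=0$.
\end{lemma}

\begin{proof}
The equation gives $\Box a\in S^{m-3}$, so $a\in S^{m-1}$ by Lemma~\ref{green}. Repeating this, we get $a\in S^{-\infty}$. The usual energy identity and Gronwall's lemma show that $E(t)=\int(|a|^2+t^2|\partial a|^2)\,dx$ satisfies $E(t)\le C(T/t)^CE(T)$ for $t\le T$. The right-hand side tends to zero as $T\to\infty$.
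\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We proceed in four steps.\\

\emph{1) The limit $T\to\infty$.} Let $(a_T,b_T)$ be the deviation of the conditional solution from the pair in Lemma~\ref{refine}. Lemma~\ref{uniform} and Sobolev's inequality give, uniformly in $T$,
\[
|\nabla_x^\alpha a_T|+|\nabla_x^\alpha\partial_ta_T|\le C_{\alpha,L}|X|^{-L}\,,\qquad|\partial_z^\alpha b_T|\le C_{\alpha,L}\,t^{-L}\,.
\]
The same bounds hold for all time derivatives. To see this, solve the equations for $(a_T,b_T)$, which are written out in \eqref{eqb} and \eqref{eqa} below, for $\partial_tb_T$ and $\partial_t^2a_T$, and differentiate repeatedly using \eqref{Mder}. Every term contains a factor that is already known to decay rapidly, and the other factors grow at most polynomially.

By the Arzel\`a--Ascoli theorem there is a sequence $T_j\to\infty$ along which $(a_{T_j},b_{T_j})$ converges, locally uniformly with all derivatives, to some $(a,b)\in S^{-\infty}\times P_c^{-\infty}$. The pair $(\psi,F)=(\bar\psi+a,\bar F+b)$ belongs to $\cX$ and solves \eqref{reduced} for $t\ge t_0$. We enlarge $t_0$ so that $|\psi|\le\delta$. Then \eqref{reducedgeo} and the Vlasov equation hold with their original coefficients.

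If $F(t,z)\ne0$, the characteristic $z(s)$ through $(t,z)$ stays in $B_1$, and
\[
F(t,z)=\lim_{s\to\infty}F(s,z(s))=\lim_{s\to\infty}f_\infty(z(s))\ge0\,.
\]
Thus $f\ge0$.\\

\emph{2) The gauge conditions.} Both $\Lambda$ and $\Gamma_\nu$ belong to $S^{-2}$. The Vlasov equation implies $\nabla^\nu J_\nu=0$. Taking the divergence of the second equation in \eqref{reducedgeo} therefore gives $\nabla^\nu\nabla_\nu\Lambda=0$. Lemma~\ref{vanish} yields $\Lambda=0$, so Maxwell's equations hold.

Together with the Vlasov equation, they imply $\nabla^\mu T_{\mu\nu}=0$. The first equation in \eqref{reducedgeo} and the contracted Bianchi identity then give
\[
\nabla^\mu\nabla_\mu\Gamma_\nu+R_\nu{}^\lambda\Gamma_\lambda=0\,.
\]
The Christoffel symbols lie in $S^{-2}$, and their derivatives and the curvature lie in $S^{-3}$. Lemma~\ref{vanish} applies again and gives $\Gamma_\nu=0$. Hence $(g,A,f)$ solves \eqref{EMV}.

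If $G=0$, the equation for $h$ in \eqref{wave} has no matter terms, and its right-hand side is quadratic in $\partial h$. It has the form treated in Lemma~\ref{vanish}, so $h=0$. This proves (i).\\

\emph{3) Completeness and absence of radiation.} Since $\psi\in S^{-1}$, the metric induced on $\{t=t_0\}$ is Euclidean up to $O(|x|^{-1})$. The second fundamental form and $\cF$ are $O(|x|^{-2})$, and each derivative gains one power. Causal curves have coordinate speed at most $2$, so this slice is a Cauchy surface.

Parametrize a causal geodesic by $t$. The coordinate components of a parallel vector $V\neq0$ along it satisfy $|dV/dt|\le Ct^{-2}|V|$. Hence $|V|$ stays between two positive constants. Applied to the tangent vector, this shows that $dt/d\lambda$ stays between two positive constants. The geodesic is thus future complete, and $\lambda$ is comparable to $t$ for large $t$. This proves (ii).

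Parallel frames are bounded by the same estimate. The coordinate components of the Riemann tensor lie in $S^{-3}$, and those of $\cF$ lie in $S^{-2}$. Finally, $\psi=\Box^{-1}\Box\psi$ by Lemma~\ref{green}. This proves (iii).\\

\emph{4) Uniqueness.} Let $(\psi',F')$ be a solution as in (iv). We enlarge $B$ and $t_1$ so that $B$ serves for both solutions and $|\psi'|\le\delta$ for $t\ge t_1$. Then $(\psi',F')$ solves \eqref{reduced}. By Lemma~\ref{leading}, $\Box(\psi'-\psi_\infty)\in S^{-4+}$, so Lemma~\ref{green} shows that $(\psi',F')\in\cX$. By Lemma~\ref{refine}, the two solutions differ by an element of $S^{-\infty}\times P_c^{-\infty}$.

We apply Lemma~\ref{energy} with $(\psi,F)$ in the role of $(\bar\psi,\bar F)$, so that $r_1=r_2=0$. This gives $N_{12,0}(t)\le C(T/t)^CN_{12,0}(T)$, and the right-hand side tends to zero as $T\to\infty$.
\end{proof}

\subsection{Proof of Lemma~\ref{refine}}\label{secrefine}

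A change of $\psi$ of order $-1-n$ causes a change of $F$ of order $-n$. By Lemmata~\ref{green} and \ref{transfer}, this in turn causes a change of $\psi$ of order $-1-n$. Counting orders alone therefore yields no improvement. The gain comes from the divergence structure of the Vlasov equation, which we record in the spaces
\[
D^{m+}:=\big\{\dv_yb'+b''\ \big|\ b'\in P_c^{m+},\ b''\in P_c^{m-1+}\big\}\subset P_c^{m+}\,.
\]
For $m<0$, the operator $b\mapsto\int_t^\infty b\,ds$ maps $P_c^{m-1+}$ to $P_c^{m+}$ and $D^{m-1+}$ to $D^{m+}$.

\begin{lemma}\label{increments}
Let $(\psi,F)\in\cX$, $n\ge1$, $a\in S^{-1-n+}$ and $b\in P_c^{-n+}$. Then
\begin{subequations}
\begin{align}
\cR_1(\psi+a,F)-\cR_1(\psi,F)-\Box a&\in S^{-4-n+}\,,\label{i1}\\
\cR_2(\psi+a,F)-\cR_2(\psi,F)&\in D^{-1-n+}\,,\label{i2}\\
\cR_2(\psi,F+b)-\cR_2(\psi,F)-\partial_tb&\in P_c^{-2-n+}\,,\label{i3}\\
\cR_1(\psi,F+b)-\cR_1(\psi,F)&\in S^{-3-n+}\,.\label{i4}
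\end{align}
If $b\in D^{-n+}$, then even
\begin{equation}\label{i5}
\cR_1(\psi,F+b)-\cR_1(\psi,F)\in S^{-4-n+}\,.
\end{equation}
\end{subequations}
\end{lemma}

\begin{proof}
The expression in \eqref{i1} is the sum of
\[
\big(g^{\alpha\beta}(\psi+a)-\eta^{\alpha\beta}\big)\partial_\alpha\partial_\beta a\,,\qquad
\big(g^{\alpha\beta}(\psi+a)-g^{\alpha\beta}(\psi)\big)\partial_\alpha\partial_\beta\psi\,,
\]
the increment of $-Q(\psi)(\partial\psi,\partial\psi)$, and $\cM\big((\Theta(\tilde\psi+\tilde a,p)-\Theta(\tilde\psi,p))F\big)$. Each of these lies in $S^{-4-n+}$, the last one by Lemma~\ref{transfer}.

For \eqref{i2}, put
\[
\kappa:=K[\psi+a]-K[\psi]=\int_0^1\partial_\psi H(\tilde\psi+s\tilde a,p)\,ds\cdot\tilde a\,.
\]
By Lemma~\ref{transfer}(i), $\kappa\in P^{-1-n+}$ and $\nabla_y\kappa\in P^{-2-n+}$. The expression in \eqref{i2} is
\[
\{F,\kappa\}=\dv_y(F\nabla_p\kappa)-\dv_p(F\nabla_y\kappa)\in D^{-1-n+}\,.
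\]

The expression in \eqref{i3} is $\{b,K[\psi]\}$, and $K[\psi]\in P^{-2+}$ by Lemma~\ref{leading}. The expression in \eqref{i4} is $\cM(\Theta(\tilde\psi,p)b)$, which is covered by Lemma~\ref{transfer}(ii). Finally, $\nabla_y[\Theta(\tilde\psi,p)]\in P^{-2}$, so multiplication by $\Theta(\tilde\psi,p)$ preserves $D^{-n+}$. By Lemma~\ref{transfer}(ii), $\cM$ maps this space into $S^{-4-n+}$, which proves \eqref{i5}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{refine}, Part I: Existence]
We construct pairs $(\psi_n,F_n)\in\cX$, $n\ge1$, with $\supp F_n(t)\subset\supp f_\infty$ and
\begin{equation}\label{ind}
\cR_1(\psi_n,F_n)\in S^{-3-n+}\,,\qquad\cR_2(\psi_n,F_n)\in P_c^{-1-n+}\,.
\end{equation}
By Lemma~\ref{leading} and $\Box\psi_\infty=-\sigma_\infty$, we can take $(\psi_1,F_1)=(\psi_\infty,f_\infty)$. Given $(\psi_n,F_n)$, we make three corrections.

First, let
\[
F_n':=F_n+\int_t^\infty\cR_2(\psi_n,F_n)\,ds\,.
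\]
The increment lies in $P_c^{-n+}$. By \eqref{i3} and \eqref{i4},
\[
\cR_1(\psi_n,F_n')\in S^{-3-n+}\,,\qquad\cR_2(\psi_n,F_n')\in P_c^{-2-n+}\,.
\]

Second, let
\[
\psi_{n+1}:=\psi_n-\Box^{-1}\cR_1(\psi_n,F_n')\,.
\]
The increment lies in $S^{-1-n+}$ by Lemma~\ref{green}. By \eqref{i1} and \eqref{i2},
\[
\cR_1(\psi_{n+1},F_n')\in S^{-4-n+}\,,\qquad\cR_2(\psi_{n+1},F_n')\in D^{-1-n+}\,.
\]

Third, let
\[
F_{n+1}:=F_n'+\int_t^\infty\cR_2(\psi_{n+1},F_n')\,ds\,.
\]
This increment lies in $D^{-n+}$, so \eqref{i3} and \eqref{i5} give \eqref{ind} for $n+1$. None of the corrections leaves $\supp f_\infty$.

It remains to sum the increments asymptotically. Let $\chi$ be a smooth function that vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. Put
\[
\bar\psi:=\psi_\infty+\sum_{n\ge1}\chi\Big(\frac{|X|}{\lambda_n}\Big)(\psi_{n+1}-\psi_n)\,,\qquad
\bar F:=f_\infty+\sum_{n\ge1}\chi\Big(\frac t{\lambda_n}\Big)(F_{n+1}-F_n)\,.
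\]
We choose $\lambda_n\to\infty$ so fast that the $n$th summands are at most $2^{-n}$ in the first $n$ seminorms of $S^{-n}$ and $P^{1-n}$, respectively. Then $\bar\psi-\psi_n\in S^{-1-n+}$ and $\bar F-F_n\in P_c^{-n+}$ for every $n$. By \eqref{ind} and Lemma~\ref{increments}, the residuals of $(\bar\psi,\bar F)$ lie in $S^{-3-n+}$ and $P_c^{-1-n+}$ for every $n$. This is \eqref{rapid}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{refine}, Part II: Uniqueness]
Let $(a,b)$ be the difference of two pairs in $\cX$ that satisfy \eqref{rapid}. Assume that $a\in S^{-1-n+}$ and $b\in P_c^{-n+}$, which is true for $n=1$.

By \eqref{i2} and \eqref{i3}, $\partial_tb\in D^{-1-n+}$. Since $b\to0$ as $t\to\infty$, we get $b\in D^{-n+}$. Now \eqref{i1} and \eqref{i5} give $\Box a\in S^{-4-n+}$, so $a\in S^{-2-n+}$ by Lemma~\ref{green}. Using \eqref{i2} with $n+1$ in place of $n$, together with \eqref{i3}, we obtain $\partial_tb\in P_c^{-2-n+}$ and hence $b\in P_c^{-1-n+}$. The claim follows by induction on $n$.
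\end{proof}

\subsection{Proof of Lemma~\ref{energy}}\label{secenergy}

We write $\psi=\bar\psi+a$, $N=N_{k,M}$ and $\ell=\lfloor k/2\rfloor+1$. Constants may change from line to line, but they depend only on the quantities named in the lemma. By \eqref{low} and Sobolev's inequality in $\R^3$ and $\R^6$,
\begin{equation}\label{pointwise}
|(t\nabla_x)^\alpha a|\le\frac Ct\,,\qquad|(t\nabla_x)^\alpha\partial a|\le\frac C{t^2}\,,\qquad|\partial_z^\alpha b|\le C\qquad\text{for }|\alpha|\le\ell+1\,.
\end{equation}
The same bounds hold for $\bar\psi$, $\partial\bar\psi$ and $\bar F$ at all orders.

In each product below, at most $k+2$ derivatives are distributed among the factors. Hence at most one factor carries more than $\ell$ derivatives. Among the factors involving $a$ or $b$, we estimate the one with the most derivatives in $L^2$, together with the weight, and all others by \eqref{pointwise}. For example, Lemma~\ref{transfer}(iii) gives $\|\tilde a\|_{H^{k+1}(B)}\le CN/t$. For every smooth function $\beta$, this rule then yields
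\begin{equation}\label{compose}
\big\|\beta(\tilde\psi,p)-\beta(\tilde\psi-\tilde a,p)\big\|_{H^{k+1}(B)}\le\frac CtN\,,\qquad
\big\|\beta(\tilde\psi,p)-\beta(\tilde\psi-\tilde a,p)\big\|_{C^\ell(B)}\le\frac Ct\,.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{energy}]
\emph{The Vlasov equation.} With $\kappa=K[\psi]-K[\bar\psi]$ we have
\begin{equation}\label{eqb}
\partial_tb+\{b,K[\psi]\}=-r_2-\{\bar F,\kappa\}\,.
\end{equation}
We apply $\partial_z^\alpha$ with $|\alpha|\le k$ and take the $L^2$ product with $\partial_z^\alpha b$. The term $\{\partial_z^\alpha b,K[\psi]\}$ contributes nothing, because Hamiltonian vector fields are divergence free.

The commutator consists of products of at most $k+1$ derivatives of $K[\psi]=K[\bar\psi]+\kappa$ with at most $k$ derivatives of $b$. The part containing $K[\bar\psi]$ is bounded in $L^2$ by $Ct^{-3/2}\|b\|_{H^k}$, by Lemma~\ref{leading}. The part containing $\kappa$ is bounded by
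\[
C\|\kappa\|_{C^\ell(B)}\|b\|_{H^k}+C\|\kappa\|_{H^{k+1}(B)}\|b\|_{C^\ell}\le\frac CtN\,,
\]
where we used \eqref{pointwise} and \eqref{compose}. Likewise, $\|\{\bar F,\kappa\}\|_{H^k}\le CN/t$. Hence
\begin{equation}\label{eb}
\Big|\frac d{dt}\|b\|_{H^k}^2\Big|\le CN\Big(\frac Nt+\|r_2\|_{H^k}\Big)\,.
\end{equation}

\emph{The wave equation.} Subtracting the equations for $\psi$ and $\bar\psi$, we get
\begin{equation}\label{eqa}
g^{\alpha\beta}(\psi)\,\partial_\alpha\partial_\beta a=-r_1+s_1+s_2-\cM s_3\,,
\end{equation}
where
\begin{align*}
s_1&=-\big(g^{\alpha\beta}(\psi)-g^{\alpha\beta}(\bar\psi)\big)\partial_\alpha\partial_\beta\bar\psi\,,\\
s_2&=Q(\psi)(\partial\psi,\partial\psi)-Q(\bar\psi)(\partial\bar\psi,\partial\bar\psi)\,,\\
s_3&=\Theta(\tilde\psi,p)\,b+\big(\Theta(\tilde\psi,p)-\Theta(\tilde\psi-\tilde a,p)\big)\bar F\,.
\end{align*}
The product rule above gives
\[
\|s_1\|_{k,M}+\|s_2\|_{k,M}\le Ct^{-3}\|a\|_{k,M}+Ct^{-2}\|\partial a\|_{k,M}\le Ct^{-4}N\,.
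\]
By \eqref{pointwise} and \eqref{compose}, $\|s_3\|_{H^k}\le CN$. Hence $\|\cM s_3\|_{k,M}\le Ct^{-3}N$ by Lemma~\ref{transfer}(iii).

We divide \eqref{eqa} by $g^{00}(\psi)$. The operator on the left becomes
\[
\mathcal L=\partial_t^2-2c^i\partial_i\partial_t-c^{ij}\partial_i\partial_j\,.
\]
Its coefficients are bounded smooth functions of $\psi$, the matrix $(c^{ij})$ is uniformly positive, and $|\partial c^i|+|\partial c^{ij}|\le Ct^{-2}$. For $|\alpha|\le k$, the commutator $t^{|\alpha|}[\mathcal L,\nabla_x^\alpha]a$ consists of terms
\[
(t\nabla_x)^{\alpha'}c\,\cdot\,(t\nabla_x)^{\alpha-\alpha'}\nabla_x\partial a\,,\qquad0\ne\alpha'\le\alpha\,,
\]
where $c$ is one of the coefficients. By the product rule, each of them is bounded by $Ct^{-4}N$ in $\|\cdot\|_{0,M}$. Altogether,
\begin{equation}\label{La}
\big\|t^{|\alpha|}\mathcal L\nabla_x^\alpha a\big\|_{0,M}\le C\big(t^{-3}N+\|r_1\|_{k,M}\big)\qquad\text{for }|\alpha|\le k\,.
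\end{equation}

\emph{Conclusion.} With $w=(|X|/t)^M$ and $a_\alpha=\nabla_x^\alpha a$, define
\[
E(t):=\|b\|_{H^k}^2+\sum_{|\alpha|\le k}t^{2|\alpha|-1}\int w^2\Big(|a_\alpha|^2+t^2|\partial_ta_\alpha|^2+t^2c^{ij}\partial_ia_\alpha\cdot\partial_ja_\alpha\Big)\,dx\,.
\]
This quantity is comparable to $N^2$. We differentiate it and integrate by parts in $x$. Since $|\partial w|\le Cw/t$, every term in which a derivative falls on $w$, on a power of $t$ or on a coefficient is bounded by $CE/t$. So is the term containing $a_\alpha\cdot\partial_ta_\alpha$. What remains of the sum over $\alpha$ is
\[
2\sum_{|\alpha|\le k}t^{2|\alpha|+1}\int w^2\,\partial_ta_\alpha\cdot\mathcal La_\alpha\,dx\,.
\]
By \eqref{La}, its modulus is at most $CN(N/t+t^2\|r_1\|_{k,M})$. Together with \eqref{eb}, this gives
\[
\Big|\frac{dE}{dt}\Big|\le\frac CtE+C\sqrt E\,\big(t^2\|r_1\|_{k,M}+\|r_2\|_{H^k}\big)\,.
\]
Gronwall's lemma, applied backward from $T$, yields \eqref{gronwall}.

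For $M>0$ the weighted integrals are not known to be finite beforehand. We therefore carry out the argument with the bounded weight $w/(1+\varepsilon w)$, which obeys the same derivative bound uniformly in $\varepsilon>0$, and then let $\varepsilon\to0$.
\end{proof}

\end{document}
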